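\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{conj}{Conjecture M}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\cite#1{{\rm [#1]}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Differences of primes almost fill a progression\\ in every very short interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A positive even number is called a \emph{Maillet number} if it is a difference of two primes, a \emph{Goldbach number} if it is a sum of two primes, and a \emph{de Polignac number} if it equals $p_{n+1}-p_n$ for infinitely many $n$. Conjecturally every even number beyond $2$ has all three properties. Our subject is the following weaker statement.

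\begin{conj}
There is a constant $C$ such that, for $H\ge(\log x)^C$ and $x\to\infty$, all but $o(H)$ of the even numbers in $(x,x+H]$ are Maillet numbers.
\end{conj}

Statements of this kind have been studied mainly for sums. Kaczorowski, Perelli and Pintz \cite{KPP} reached intervals of length $(\log x)^C$ under the Generalized Riemann Hypothesis. Without a hypothesis a power of $x$ has been needed; Grimmelt \cite{Gri} obtained $H=x^{7/120+\eps}$.

For differences, much shorter intervals are accessible if one asks only for a positive proportion. Pintz \cite{Pin1} proved that $[x,x+x^\eps]$ contains a Maillet number for $x>x_0(\eps)$, and announced that a positive proportion of the even numbers in $[x,x+(\log x)^C]$ are Maillet numbers. After Zhang's theorem he showed \cite{Pin2} that the de Polignac numbers have bounded gaps. Granville, Kane, Koukoulopoulos and Lemke Oliver \cite{GKKL} bounded their density from below by $1/354$. Very recently Li and Ma \cite{LM}, using the sieve of Merikoski \cite{Mer}, proved that every interval of $H$ positive integers contains at least $(1/6-o(1))H$ of them.

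These results do not produce any progression in which almost every term is represented in short intervals. The density bounds use only that a difference is found in every large admissible tuple, or between two of any four parts of it. The set $\{d:\|d\sqrt2\|\le1/3\}$ has both properties, and it misses a third of every progression.

We prove Conjecture M for the multiples of a fixed integer.

\begin{thm}\label{th:1}
There are a constant $C$ and an even integer $q\ge2$ such that, for $H\ge(\log x)^C$ and $x\to\infty$, all but $o(H)$ of the multiples of $q$ in $(x,x+H]$ are differences of two primes.
\end{thm}

This is unconditional, and it contains both results of \cite{Pin1} quoted above. It follows from an alternative in which each branch says considerably more.

\begin{thm}\label{th:2}
There are absolute constants $C,c>0$ such that for every $\eta>0$ there is an even $q=q(\eta)$ for which at least one of the following holds.
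\begin{itemize}
\item[\rm(A)] For all $x\ge0$ and $H\ge1$, all but $O(H^{1-c})$ of the multiples of $q$ in $(x,x+H]$ are de Polignac numbers.
\item[\rm(B)] For $x>x_0(\eta)$ and $H\ge(\log x)^C$, all but at most $\eta H$ of the even numbers in $(x,x+H]$ are both Maillet and Goldbach numbers.
\end{itemize}
\end{thm}

If (A) holds for some $\eta$, then Theorem \ref{th:1} holds with $q=q(\eta)$. Otherwise it holds with $q=2$.

The same argument shows that, in this range, the proportion $1/6$ is already reached by progressions which consist almost entirely of Maillet numbers.

\begin{thm}\label{th:3}
There is an absolute constant $C$ such that for every $\eta>0$ there is a $q$ with the following property. For $x>x_0(\eta)$ and $H\ge(\log x)^C$, the interval $(x,x+H]$ contains disjoint progressions of difference $q$ and length $[\log x]$, with at least $(1/6-\eta)H$ terms altogether, such that all but at most $\eta H$ of these terms are Maillet numbers.
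\end{thm}

Consequently, for any irrational $\alpha$ and any arc $J\subset\mathbb R/\Z$, at least $(|J|/6-o(1))H$ Maillet numbers $d\in(x,x+H]$ satisfy $\alpha d\in J$.

We have not been able to show that $q=2$ is always permissible in Theorem \ref{th:1}, so Conjecture M remains open. Our method does not exclude that the primes near $y$ and near $y+x$ always lie in a single class modulo $3$, which changes slowly with $y$. The modulus in Theorem \ref{th:1} and the thresholds $x_0$ are ineffective.

As in \cite{Pin1}, we use hypothetical exceptions to build a tuple whose translates contain a prime unexpectedly often. For this we take the Maynard--Tao weights \cite{May} and the second moment argument of Banks, Freiberg and Maynard \cite{BFM}. We need a sieve constant below $4$ in that argument. Merikoski \cite{Mer} obtained one from Chen's sieve; we deduce one from \cite{Pol1}. The closest predecessor of Theorem \ref{th:2} is due to Benatar \cite{Ben}. Assuming a level of distribution above $1/2$, he showed that either the Goldbach numbers have bounded gaps or almost all even numbers are differences of primes infinitely often. Our use of the K\H{o}v\'ari--S\'os--Tur\'an theorem comes from his paper.

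The additional ingredient is Lemma \ref{lem:6}. It states that sieve-weighted primes may be replaced by their averages over short progressions, with a modulus independent of the tuple. Its proof reads a bilinear sum as a determinant equation between primitive vectors and estimates a trace. This device appears in recent work on shifted primes and correlations \cite{JLL}, \cite{Lic}, \cite{LWW}, and to our knowledge goes back to preprints of OpenAI. We apply it relative to sieve majorants, in the manner of Green and Tao \cite{GT}, so that no logarithm is lost.

\section{Notation and lemmata}

We write $\cP$ for the set of primes, $e(t)=e^{2\pi it}$, and $\E$ for an average or an expectation. Let $X\to\infty$ and $\cL=\log X$. The letter $\cI$ denotes an interval of length $X$ inside $[X/2,6X]$.

Let $k$ be a large absolute constant and $K=2k$. Let $\cH$ be a fixed set of $K$ integers which occupies $\omega_p<p$ classes modulo each prime $p$. Put
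\[
\fS=\prod_p\Bigl(1-\frac{\omega_p}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-K}\gg_k1,
\qquad \kappa_r=\prod_{p\mid r}\Bigl(1-\frac{\omega_p}p\Bigr)^{-1}.
\]
A class $a\bmod r$ is \emph{admissible} if $(a+h,r)=1$ for all $h\in\cH$.

Implied constants may depend on $k$ and on the smooth functions below, \emph{but not on $\cH$}. The terms $o(1)$, and the meaning of ``large $X$'', may depend on all fixed objects, including $\cH$. The exponent in $\cL^{O(1)}$ depends only on $k$. We use three lengths,
\[
L=[\cL^{C_0}],\qquad Y=L^2,\qquad M=L^3,
\]
where $C_0=C_0(k)\ge3$ is so large that each term $\cL^{O(1)}$ below is $o(L^{1/2})$.

For a smooth compactly supported $f:[0,\infty)\to\mathbb R$ put
\[
\lambda_f(n)=\sum_{d\mid n}\mu(d)f\Bigl(\frac{\log d}{\cL}\Bigr),\qquad
\nu_f=\cL\lambda_f^2,\qquad c(f)=\int_0^\infty f'(t)^2\,dt .
\]
The \emph{width} of $f$ is the supremum of its support. A \emph{product weight} is a function
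\[
\nu(n)=\fS^{-1}\prod_{h\in\cH}\nu_{f_h}(n+h)
\]
whose width, the sum of the widths of the $f_h$, is at most $1/20$. We put $c(\nu)=\prod_h c(f_h)$, and extend $c$ linearly to combinations of product weights. Since $\nu(n)\le X^{o(1)}$ for $n\asymp X$, moving the ends of $\cI$ by $X^{o(1)}$ is always harmless.

A \emph{model} with $r\le8K$ forms is a sequence of independent random sets $S_p\subset\{1,\dots,r\}$, indexed by the primes, with $\PP(i\in S_p)\le3/p$. For squarefree $d$ we write $d\mid\mathbf n_i$ if $i\in S_p$ for all $p\mid d$. This defines the random variables $\nu_f(\mathbf n_i)$. The model is \emph{regular} if for $p>M^2$
\[
\PP(i\in S_p)=1/p+O(p^{-2}),\qquad \PP(|S_p|\ge2)=O(p^{-2}).
\]
The first lemma is the usual calculation with smooth Selberg weights; compare \cite{GT} and \cite{Pol2}.

\begin{lemma}\label{lem:1}
In every model $\E\prod_i\nu_{f_i}(\mathbf n_i)\ll\cL^{O(1)}$. Uniformly for regular models,
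\[
\E\prod_i\nu_{f_i}(\mathbf n_i)=\prod_ic(f_i)\prod_p\Bigl(1-\frac1p\Bigr)^{-r}\PP(S_p=\emptyset)+o(1).
\]
\end{lemma}

\begin{proof}
Write $f_i(t)=\int e^{-(1+\mathrm i\xi)t}\tilde f_i(\xi)\,d\xi$ with $\tilde f_i$ rapidly decreasing, and put $z_i=(1+\mathrm i\xi_i)/\cL$, $z_i'=(1+\mathrm i\xi_i')/\cL$. The expectation equals
\[
\cL^r\int\prod_pE_p\prod_i\tilde f_i(\xi_i)\tilde f_i(\xi_i')\,d\xi_i\,d\xi_i',\qquad
E_p=\E\prod_{i\in S_p}(1-p^{-z_i})(1-p^{-z_i'}).
\]
We have $E_p=1+O(p^{-1-1/\cL})$. This gives the first claim, and allows us to restrict to $|\xi_i|,|\xi_i'|\le\cL^{1/2}$. Put
\[
G_p=E_p\prod_i\frac{1-p^{-1-z_i-z_i'}}{(1-p^{-1-z_i})(1-p^{-1-z_i'})},\qquad
G_p^0=\Bigl(1-\frac1p\Bigr)^{-r}\PP(S_p=\emptyset).
\]
Both are $1+O(1/p)$, both are $1+O(p^{-2})$ for $p>M^2$, and their difference is $O(\cL^{-1/2}p^{-1}\log p)$. Hence $\prod G_p=\prod G_p^0+O(\cL^{-1/3})$, and both products are at most a fixed power of $\log\cL$ in size. The remaining factors are
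\[
\cL\,\frac{\zeta(1+z_i+z_i')}{\zeta(1+z_i)\zeta(1+z_i')}
=\bigl(1+O(\cL^{-1/2})\bigr)\frac{(1+\mathrm i\xi_i)(1+\mathrm i\xi_i')}{2+\mathrm i\xi_i+\mathrm i\xi_i'} .
\]
The integral of the last fraction against $\tilde f_i(\xi_i)\tilde f_i(\xi_i')$ is $c(f_i)$.
\end{proof}

\begin{lemma}\label{lem:2}
Let $\Delta_1,\dots,\Delta_r$ be integer-valued functions on a finite set $\mathcal U$, with $0<|\Delta_i|\le D$, each taking any given value at most $E$ times. Let $s_p\ge0$ be functions on $\mathcal U$ with $|s_p-1|\le A/p$, and with $|s_p-1|\le A/p^2$ wherever $p\nmid\Delta_1\cdots\Delta_r$. Put $s=\prod_ps_p$ and $s_{\le v}=\prod_{p\le v}s_p$. Then for $j,v\ge1$
\[
\sum_{\mathcal U}s^j\ll_{A,r,j}DE,\qquad \sum_{\mathcal U}|s-s_{\le v}|^j\ll_{A,r,j}DE\,v^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\xi_v(n)=\sum_{p\mid n,\,p>v}1/p$ and $Z=\exp(A\sum_i\xi_1(\Delta_i))$. Then $s,s_{\le v}\ll Z$ and
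\[
|s-s_{\le v}|\ll Z\min\Bigl(1,\frac1v+\sum_i\xi_v(\Delta_i)\Bigr).
\]
On $1\le n\le D$ the mean of $\xi_v$ is $O(1/v)$, and that of $e^{t\xi_1}$ is at most $\prod_p(1+(e^{t/p}-1)/p)\ll_t1$. Now apply H\"older's inequality.
\end{proof}

Call $\mathbf j=(j_1,\dots,j_r)$ \emph{generic} if $j_i-j_{i'}\notin\cH-\cH$ for $i\ne i'$. Put
\[
s_p(\mathbf j)=\Bigl(1-\frac{\omega_p(\mathbf j)}p\Bigr)\Bigl(1-\frac{\omega_p}p\Bigr)^{-r},
\]
where $\omega_p(\mathbf j)$ counts the classes modulo $p$ occupied by $\bigcup_i(\cH+j_i)$. For $r\le4$ these factors satisfy the conditions of Lemma \ref{lem:2} on generic tuples, with $A=A(k)$ and the functions $j_i-j_{i'}+h-h'$.

\begin{lemma}\label{lem:3}
Let $\nu,\nu_1,\dots,\nu_4$ be product weights, and let $n$ run over an interval of length $\asymp X$.

{\rm(a)} For $r\le4$ and $|j_i|\le3M$ we have $\E_n\prod_{i\le r}\nu_i(n+j_i)\ll\cL^{O(1)}$. For generic $\mathbf j$ this average is $s(\mathbf j)\prod_ic(\nu_i)+o(1)$, uniformly.

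{\rm(b)} The mean of $\nu$ on a fixed admissible class modulo a squarefree $r$ is $\kappa_rc(\nu)+o(1)$.

{\rm(c)} For $h\in\cH$ and fixed $0<\rho\le1/10$, the $n$ for which $n+h$ has a prime factor $\le X^\rho$ contribute $O(\rho^2)$ to $\E_n\nu(n)$.
\end{lemma}

\begin{proof}
On expanding the weights we obtain $O(X^{2/5})$ congruence conditions. So $n$ may be replaced by independent uniform residues modulo each prime, except that in (b) the residues at $p\mid r$ are prescribed. Now (a) and (b) follow from Lemma \ref{lem:1}.

For (c), insert the condition $p_0\mid n+h$ in the proof of Lemma \ref{lem:1}. The factor $E_{p_0}$ becomes $O(|z_hz_h'|p_0^{-1}\log^2p_0)$. The product of the other $G_p$ is $\fS/G_{p_0}^0+o(1)\ll\fS$. Thus $p_0$ contributes $O(p_0^{-1}\cL^{-2}\log^2p_0)$, and we sum over $p_0\le X^\rho$.
\end{proof}

The non-generic tuples form a proportion $O(1/M)$, so Lemmas \ref{lem:2} and \ref{lem:3} give
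\begin{equation}\label{eq:mom}
\E_n\Bigl(\frac1M\sum_{|j|\le3M}\nu(n+j)\Bigr)^4\ll1,\qquad
\sum_{|d|\le2M}\bigl(\E_n\nu(n)\nu(n+d)\bigr)^8\ll M.
\end{equation}

For finitely supported $\phi,\psi:\Z\to\mathbb R$ and a fixed modulus $q$ define
\begin{gather*}
R_\phi(d)=\frac1X\sum_n\phi(n)\phi(n+d),\qquad \|\phi\|_2^2=R_\phi(0),\\
\|\phi\|_\Box^4=\E_{1\le j,j'\le M}R_\phi(j-j')^2,\\
[\phi,\psi](N)=\frac1X\sum_n\phi(n)\psi(N\pm n),\qquad
\phi^\flat(n)=\E_{1\le l\le L}\,\phi(n+ql).
\end{gather*}

\begin{lemma}\label{lem:4}
$\|\cdot\|_\Box$ is a translation-invariant norm, and for either sign and any $x$
\[
\sum_{x<N\le x+M}[\phi,\psi](N)^2\ll M\|\phi\|_\Box^2\|\psi\|_\Box^2 .
\]
\end{lemma}

\begin{proof}
$\|\phi\|_\Box$ is the Schatten $4$-norm of the matrix $A_\phi$ with entries $(XM)^{-1/2}\phi(y+j)$, $y\in\Z$, $1\le j\le M$. After translating and possibly reflecting $\psi$, we may take the upper sign and $x=-M/2$. The entries of $A_\phi^TA_\psi$ are $M^{-1}[\phi,\psi](j'-j)$, and its Hilbert--Schmidt norm is at most $\|\phi\|_\Box\|\psi\|_\Box$.
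\end{proof}

The two main lemmata will be proved in Sections 4 and 5.

\begin{lemma}\label{lem:5}
There are absolute constants $k$ and $c_0>0$, and a finite linear combination $w\ge0$ of product weights of width $\le10^{-6}$, with the following properties. Its coefficients and smooth functions do not depend on $\cH$, and $c(w)=1$. If $\cH_1\subset\cH$ has $k$ elements, $r$ is fixed and squarefree, and $a\bmod r$ is admissible, then
\[
\E_{n\in\cI,\ n\equiv a\,(r)}\,w(n)\,1_{(n+\cH_1)\cap\cP\ne\emptyset}\ge\Bigl(\frac14+c_0-o(1)\Bigr)\kappa_r .
\]
\end{lemma}

\begin{lemma}\label{lem:6}
Let $\nu$ be a product weight of width $\le10^{-6}$, let $h\in\cH$, and put $F(m)=1_\cP(m)\,(\nu1_\cI)(m-h)$. Then $\|F\|_\Box\ll1$. For every $\eta>0$ there is a $Q$, independent of $\cH$, such that for each fixed multiple $q$ of $Q!$ and all large $X$
\[
\|F-F^\flat\|_\Box\le\eta .
\]
\end{lemma}

\section{Proof of Theorems 2 and 3}

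Take $k$ and $w$ from Lemma \ref{lem:5}. Given $\eta>0$, choose $Q\ge K+3$ so that Lemma \ref{lem:6} applies to all product weights occurring in $w$. Put $q=Q!$ and $r=\prod_{p\le Q}p$. Note that $q$ has been chosen before $\cH$.

Let $0\le b<q$ and $6\mid b$. We call $b$ \emph{blocked} if there are $k$-element sets $\cH_1\subset q\Z$ and $\cH_2\subset b+q\Z$ such that all elements of $\cH_2-\cH_1$ are positive and none is a de Polignac number.

Suppose that $b$ is not blocked. Let $\mathcal D$ be the set of $d\equiv b\pmod q$ in $(x,x+H]$ which are not de Polignac numbers, and let $n=\lceil H/q\rceil+1$. Join $h\in\{q,2q,\dots,nq\}$ to $h+d$ for all $d\in\mathcal D$. This gives a bipartite graph with $O(n)$ vertices and $n|\mathcal D|$ edges, and without a complete bipartite subgraph $K_{k,k}$. By \cite{KST} such a graph has $O(n^{2-1/k})$ edges. Hence
\begin{equation}\label{eq:kst}
|\mathcal D|\ll H^{1-1/k}\qquad(x\ge0,\ H\ge1).
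\end{equation}

Suppose now that $b$ is blocked, and fix $\cH=\cH_1\cup\cH_2$. We have $\omega_2=\omega_3=1$ and $\omega_p\le2$ for $p\le Q$, so $\omega_p<p$ for all $p$. Let $X=x/3$ and $\cI=(X,2X]$. For differences we take the upper sign in $[\cdot,\cdot]$ and $\cI'=(4X,5X]$. For sums, which we consider only when $b=0$, we take the lower sign and $\cI'=\cI$. In both cases $N\pm\cI$ and $\cI'$ differ by $O(M)$ integers when $x<N\le x+M$. A dash on a function indicates that $\cI$ is replaced by $\cI'$. Put
\[
\Phi(m)=1_\cP(m)\sum_{h\in\cH}(w1_\cI)(m-h),\qquad \Gamma=[\Phi^\flat,\Phi'^\flat].
\]
If $[\Phi,\Phi'](N)>0$, then $N$ is a difference, respectively a sum, of two primes. Lemmas \ref{lem:4} and \ref{lem:6} give
\begin{equation}\label{eq:approx}
\sum_{x<N\le x+M}\bigl([\Phi,\Phi'](N)-\Gamma(N)\bigr)^2\ll\eta^2M
\end{equation}
with an absolute constant. Translating $\phi^\flat$ by $ql$ changes it by at most $2|l|L^{-1}\|\phi\|_2$ in the norm $\|\cdot\|_2$. Since $\|\Phi\|_2\|\Phi'\|_2\ll\cL^{O(1)}$, we also have, uniformly,
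\begin{equation}\label{eq:inv}
\Gamma(N+ql)=\Gamma(N)+o(1)\qquad(|l|\le L^{1/2}).
\end{equation}
We shall show that, with an absolute $c_1>0$,
\begin{equation}\label{eq:pos}
\max\bigl(\Gamma(N-b),\Gamma(N),\Gamma(N+b)\bigr)\ge2c_1\qquad(x<N\le x+M,\ 2\mid N).
\end{equation}

Let $G(n)=(w1_\cI)(n)$ if $n+\cH$ contains a prime, and $G(n)=0$ otherwise. Suppose that $n$ is large and both $n+\cH_1$ and $n+\cH_2$ contain primes. The last prime in the first set and the first prime in the second are not consecutive, because $b$ is blocked by these sets. So $n+t$ is prime for one of finitely many $t\notin\cH$. We bound $1_\cP(n+t)$ by $\nu_f(n+t)/\cL$, where $f(0)=1$ and $f$ has small width. Lemma \ref{lem:1} then shows that such $n$ have total $w$-weight $o(X)$. Applying Lemma \ref{lem:5} to $\cH_1$ and to $\cH_2$, we obtain for each admissible $a\bmod r$
\begin{equation}\label{eq:half}
\E_{n\in\cI,\ n\equiv a\,(r)}G(n)\ge\Bigl(\frac12+2c_0-o(1)\Bigr)\kappa,\qquad \kappa=\kappa_r .
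\end{equation}

Let $u$ equal $\kappa$ on those $n\in\cI$ which are admissible modulo $r$, and $0$ elsewhere. We claim that
\begin{equation}\label{eq:flat}
\|(w1_\cI)^\flat-u\|_2=o(1).
\end{equation}
Clearly $\|u\|_2^2=\kappa+o(1)$. By Lemma \ref{lem:3}(b), also $X^{-1}\sum_nu(n)(w1_\cI)^\flat(n)=\kappa+o(1)$. By Lemma \ref{lem:3}(a), $\|(w1_\cI)^\flat\|_2^2$ is within $o(1)$ of the mean of $s(ql,ql')$ over the generic pairs with $l,l'\le L$. Here $s_p=(1-\omega_p/p)^{-1}$ for $p\mid q$, and for $p\nmid q$ the mean of $s_p$ over $l,l'\bmod p$ is $1$. We truncate at $v$ by Lemma \ref{lem:2}, with constants that may now depend on $q$, and let first $X$ and then $v$ tend to infinity. The mean is $\kappa+o(1)$, and \eqref{eq:flat} follows.

Put $g=\min(G^\flat,u)$. As $G\le w1_\cI$ and $r\mid q$, \eqref{eq:flat} shows that \eqref{eq:half} also holds for $g$. Since $0\le g,g'\le\kappa$, we have
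\[
g(n)g'(N\pm n)\ge\kappa\bigl(g(n)+g'(N\pm n)-\kappa\bigr).
\]
Sum this over those $n\in\cI$ for which $n$ and $N\pm n$ are both admissible modulo $r$. This condition excludes $\omega_p'\le2\omega_p$ classes modulo each $p\mid r$, and $\omega_2'=1$ for even $N$. We get
\[
[g,g'](N)\ge4c_0\prod_{p\mid r}\frac{1-\omega_p'/p}{(1-\omega_p/p)^2}-o(1).
\]
The factor at $2$ is $2$, the factor at $3$ is at least $3/4$, and the factor at $p\ge5$ is at least $1-4(p-2)^{-2}$. Thus $[g,g'](N)\gg1$.

On the other hand $G(n)\le\sum_h\Phi(n+h)$, so
\[
[g,g'](N)\le[G^\flat,G'^\flat](N)\le\sum_{h,h'\in\cH}\Gamma(N+h'\mp h).
\]
Each $h'\mp h$ is congruent to $0$, $b$ or $-b$ modulo $q$. So \eqref{eq:inv} yields \eqref{eq:pos}.

By \eqref{eq:approx}, at most $O(\eta^2M)$ integers $N\in(x,x+M]$ with $\Gamma(N)\ge c_1$ fail to be represented. Put $C=3C_0+1$. For $H\ge(\log x)^C$, the interval $(x,x+H]$ is a disjoint union of such basic intervals, each with its own $X$ and $M$, and of a remainder of length $o(H)$.

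If $0$ is not blocked, then \eqref{eq:kst} gives (A). If $0$ is blocked, then \eqref{eq:pos} gives (B) with $O(\eta^2H)$ exceptions. After adjusting $\eta$, this proves Theorem \ref{th:2}, and hence Theorem \ref{th:1}.

For Theorem \ref{th:3}, suppose first that no $b$ is blocked. By \eqref{eq:kst} almost all multiples of $6$ in $(x,x+H]$ are then Maillet numbers, and we cut the multiples of $6$ into progressions. If some $b$ is blocked, \eqref{eq:pos} shows that $\Gamma(N)\ge2c_1$ for at least $M/6-O(q)$ integers $N$ in each basic interval. Cut the basic interval, apart from $o(M)$ integers, into progressions of difference $q$ and length $[\log x]$, and keep those which contain such an $N$. By \eqref{eq:inv} we have $\Gamma\ge c_1$ on all of them. This proves Theorem \ref{th:3}.

\section{Proof of Lemma 5}

Besides the Bombieri--Vinogradov theorem we use two known results.

The first is \cite{Pol1, Theorem 1.1}. There is a $\delta_0\in(0,1/10)$ such that for every $A>0$
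\begin{equation}\label{eq:mpz}
\sum_m\Bigl|\psi(t;m,a_m)-\frac t{\varphi(m)}\Bigr|\ll_AX\cL^{-A}\qquad(X/3\le t\le7X).
\end{equation}
Here $m\le X^{0.52}$ runs over the squarefree integers with no prime factor above $X^{\delta_0}$. The class $a_m$ is determined by arbitrary reduced classes $a_p\bmod p$, and the bound is uniform in these.

The second is the linear sieve (\cite{FI, Chapters 11--12}, \cite{HR, Chapter 8}). Take local densities $\pi_p=1/p+O(p^{-2})$, $\pi_p\le1/2$, at the primes $p>v$, and put $U(z)=\prod_{v<p<z}(1-\pi_p)$. For $s=\log D/\log z\ge2$ there are sums $\Theta^\pm_{D,z}(n)=\sum_{d\mid n}\lambda_d^\pm$, which bound from above and below the indicator of having no prime factor in $(v,z)$. Here $|\lambda^\pm_d|\le1$, and $d\le D$ is a product of distinct primes from $(v,z)$. As $D\to\infty$, their means are at most $U(z)(\mathsf F(s)+o(1))$ and at least $U(z)(\mathsf f(s)-o(1))$, respectively. The function $\mathsf F$ is strictly decreasing, $3\mathsf F(3)=2e^\gamma$, and $(s\mathsf F(s))'=\mathsf f(s-1)$ for $s>3$.

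\medskip\noindent\emph{A majorant with constant below $4$.}
Let $0<\delta\le\min(\delta_0,10^{-6})$, $D=X^{1/2-2\delta}$ and $z_0=X^{\delta_0}$. Put
\[
\Theta(n)=\Theta^+_{X^{0.51},z_0}(n)-\sum_{\substack{z_0\le p<D^{1/3}\\ p\mid n}}\Theta^-_{D/p,p}(n).
\]
By Buchstab's identity $\Theta\ge0$ everywhere, and $\Theta\ge1$ on the primes above $D$. Write $U(z)\sim\mathfrak c\,e^{-\gamma}/\log z$ and $s_0=\log D/\log z_0$. By partial summation the mean of the sum over $p$ is at least
\[
\frac{\mathfrak c\,e^{-\gamma}}{\log D}\Bigl(\int_3^{s_0}\mathsf f(s-1)\,ds-o(1)\Bigr)
=\frac{\mathfrak c\,e^{-\gamma}}{\log D}\bigl(s_0\mathsf F(s_0)-2e^\gamma-o(1)\bigr).
\]
Hence the mean of $\Theta$ is at most
\begin{equation}\label{eq:theta}
\frac{\mathfrak c}{\cL}\Bigl(\frac4{1-4\delta}-\frac{\mathsf F(s_0)-\mathsf F(0.51/\delta_0)}{e^\gamma\delta_0}+o(1)\Bigr)\le(4-c_2)\frac{\mathfrak c}{\cL}
\end{equation}
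with an absolute $c_2>0$, if $\delta$ is small enough. We fix such a $\delta$.

\medskip\noindent\emph{The weight.}
Let $\eps>0$ be small in terms of $c_2$. Let $g(t)$ be the positive multiple of $1/t$ on $[K^{-1}(\log K)^{-3/2},\delta/8]$ with $\int g^2=1$, let $g=0$ elsewhere, and put $\beta=(\int g)^2$. As $K\to\infty$,
\[
K\int tg(t)^2\,dt\sim(\log K)^{-1/2},\qquad K\beta\sim(\log K)^{1/2}.
\]
So independent variables $t_1,\dots,t_K$ with density $g^2$ have sum at most $\delta/8$ with probability tending to $1$. For a function $\Lambda(t_1,\dots,t_K)$ put
\[
J_i=\int\Bigl(\int\Lambda\,dt_i\Bigr)^2,\qquad J_{ij}=\int\Bigl(\iint\Lambda\,dt_i\,dt_j\Bigr)^2,
\]
the outer integrals being over the other variables. Take $\prod_ig(t_i)$, restrict it to $\sum t_i\le\delta/4$, approximate it in $L^2$, and normalize. For large $K$ this gives a finite sum $\Lambda=\sum_\ell\prod_iu_{\ell i}(t_i)$ of smooth products, each supported in $\sum t_i\le\delta/2$, with
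\begin{equation}\label{eq:J}
\int\Lambda^2=1,\quad J_i\ge(1-\eps)\beta,\quad J_{ij}\le(1+\eps)\beta^2,\quad k\beta\ge1/\eps .
\end{equation}
Let $f_{\ell i}(t)=\int_t^\infty u_{\ell i}$, write $\cH=\{h_1,\dots,h_K\}$, and define
\[
w(n)=\fS^{-1}\cL^K\Bigl(\sum_\ell\prod_i\lambda_{f_{\ell i}}(n+h_i)\Bigr)^2 .
\]
Since $4\cL\lambda_f\lambda_{\tilde f}=\nu_{f+\tilde f}-\nu_{f-\tilde f}$, this is a combination of product weights of width $\le\delta$, and $c(w)=\int\Lambda^2=1$.

If $n+h_i$ is prime, then $\lambda_f(n+h_i)=f(0)$. In that case $w=\fS^{-1}\cL w_i$, where $w_i$ is $\cL^{K-1}$ times the analogous square built from $\int\Lambda\,dt_i$. Likewise $w=\fS^{-1}\cL^2w_{ij}$ if $n+h_i$ and $n+h_j$ are both prime.

\medskip\noindent\emph{The two moments.}
By splitting the class $a\bmod r$ we may replace $r$ by $W=\prod_{p\le v}p$, where the fixed number $v$ is large in terms of $r$, $\eps$, $K$ and the diameter of $\cH$. Put $\Omega=W/\varphi(W)$, so that $\kappa_W\fS=(1+O(1/v))\Omega^K$, and write
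\[
\langle\phi\rangle=\kappa_W^{-1}\,\E_{n\in\cI,\ n\equiv a\,(W)}\,w(n)\phi(n).
\]
Fix $i$. Consider the model on the indices $l\ne i$ in which $S_p=\emptyset$ for $p\le v$, while for $p>v$ each singleton has probability $1/(p-1)$ and otherwise $S_p=\emptyset$.

The mean of $w_i$, or of $w_{ij}(n)\Theta(n+h_j)$, over our $n$ with $n+h_i$ prime equals its expectation in this model, up to $O(\cL^{-10})$. Indeed, on expansion the non-vanishing terms count primes in reduced classes to squarefree moduli $m$. Each $m$ occurs $\tau(m)^{O(1)}$ times, with coefficients $O(\cL^{K})$. Either $m\le WX^{1/2-\delta}$, and the Bombieri--Vinogradov theorem applies, or $m$ is a modulus allowed in \eqref{eq:mpz}. For $p\mid m$, $p>v$, the class is one of the $h_i-h_l$. We therefore average \eqref{eq:mpz} over independent choices of $a_p$ among these. The divisor factors are removed by Cauchy's inequality and the trivial bound.

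The primes have density $(1+o(1))\Omega/\cL$ in the class $a+h_i\bmod W$. So Lemma \ref{lem:1} gives
\[
\langle1_\cP(n+h_i)\rangle=(1+O(1/v))J_i+o(1).
\]
For the pairs we use a second model. In it, for $p>v$, the indices $l\ne i$ enter $S_p$ independently with probability $\pi_p=1/(p-K+1)$. The empty set and the singletons have probabilities in the first model equal to $1+O(p^{-2})$ times those in the second. As $w_{ij}\Theta\ge0$, its expectation in the first model is at most $1+O(1/v)$ times that in the second, where $w_{ij}$ and $\Theta$ are independent. We apply Lemma \ref{lem:1} to $w_{ij}$, and \eqref{eq:theta} with $\mathfrak c=(1+O(1/v))\Omega$ to $\Theta$. This gives
\[
\langle1_\cP(n+h_i)1_\cP(n+h_j)\rangle\le(4-c_2)(1+O(1/v))J_{ij}+o(1).
\]
Let $Z$ be the number of primes in $n+\cH_1$. By \eqref{eq:J},
\[
\langle Z\rangle\ge(1-2\eps)k\beta,\qquad \langle Z^2\rangle\le\langle Z\rangle+(4-c_2)(1+2\eps)(k\beta)^2 .
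\]
Therefore $\langle1_{Z>0}\rangle\ge\langle Z\rangle^2/\langle Z^2\rangle\ge(4-c_2+O(\eps))^{-1}$, with an absolute implied constant. For small $\eps$ this exceeds $1/4$, which proves Lemma \ref{lem:5}.

\section{Proof of Lemma 6}

After a translation and the removal of a constant factor we may assume that $h=0\in\cH$ and
\[
F=\cL\,1_\cP V1_\cI,\qquad V(n)=\fS^{-1}\prod_{h\in\cH,\ h\ne0}\nu_{f_h}(n+h).
\]
Define
\begin{equation}\label{eq:E}
\begin{split}
\cE_\phi(\theta)&=\frac1X\sum_y\bigl|\E_{1\le j\le M}\phi(y+j)e(j\theta)\bigr|^2\\
&=\frac1M\sum_d\Bigl(1-\frac{|d|}M\Bigr)_+R_\phi(d)e(d\theta).
\end{split}
\end{equation}
Then $\cE_\phi(\theta)^{1/2}$ is a translation-invariant seminorm in $\phi$, bounded by $\|\phi\|_2$. Our minor arcs are
\[
\fm(Q)=\{\theta:\ \|t\theta\|>Q/Y\text{ for all integers }1\le t\le Q\}.
\]
We shall use twice the following inequality. Let $|\phi|\le\varpi$ and $|\phi'|\le\varpi'$ on finite sets, and let $\mathbf M$ be the matrix with entries $\sqrt{\varpi(P)\varpi'(P')}\,\cK(P,P')$. Then
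\begin{equation}\label{eq:tr}
\Bigl|\sum_{P,P'}\phi(P)\phi'(P')\cK(P,P')\Bigr|^4\le\Bigl(\sum\varpi\Bigr)^2\Bigl(\sum\varpi'\Bigr)^2\operatorname{tr}\bigl((\mathbf M\mathbf M^*)^2\bigr),
\end{equation}
because the trace is at least the fourth power of the operator norm.

In the next three lemmata $X^{1/200}/2\le A\le B$ and $X/8\le AB\le6X$. The first is a standard consequence of Weil's bound; compare \cite{LWW, Lemma A.1}.

\begin{lemma}\label{lem:7}
Let $\Psi$ be supported in $[1/2,3]^2\times[-3,3]$, bounded by $1$, with Lipschitz constant $X^{o(1)}$. For $\gamma=\bigl(\begin{smallmatrix}a&c\\ b&d\end{smallmatrix}\bigr)\in SL_2(\Z)$ write $\Psi(\gamma)=\Psi(a/A,b/B,c/A)$. For squarefree $m\le X$ and $\gamma_0\in SL_2(\Z/m)$,
\[
\sum_{\gamma\equiv\gamma_0\,(m)}\Psi(\gamma)=\frac1{|SL_2(\Z/m)|}\sum_\gamma\Psi(\gamma)+O(mX^{1-1/2000}).
\]
\end{lemma}

\begin{proof}
We first count the $\gamma\equiv\gamma_0$ with $(a,b,c)$ in a box $I_1\times I_2\times I_3$ within the given ranges. Fix $a\equiv a_0\pmod m$ and let $m_1=(a_0,m)$. The conditions
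\[
b\equiv b_0,\quad c\equiv c_0\pmod m,\qquad bc\equiv ad_0-1\pmod{am}
\]
define a set $\mathcal V_a\subset(\Z/am)^2$. Modulo $m/m_1$ it is a single point. Modulo $am_1$ the entry $b$ is any unit congruent to $b_0$ modulo $m_1$, and $c=(ad_0-1)\bar b$. Thus $|\mathcal V_a|=\varphi(a)m_1/\varphi(m_1)$.

Detect the condition on $b$ modulo $m_1$ by additive characters. Weil's bound $|S(t,t';n)|\le\tau(n)(t,t',n)^{1/2}n^{1/2}$ then gives
\[
\sum_{(b,c)\in\mathcal V_a}e\Bigl(\frac{tb+t'c}{am}\Bigr)\ll X^{o(1)}m\,a^{1/2}(t,t',a)^{1/2}.
\]
By completion, the number of $(b,c)\in I_2\times I_3$ is
\[
|I_2||I_3||\mathcal V_a|(am)^{-2}+O(X^{o(1)}mA^{-1/2}B).
\]
Now $|\mathcal V_a|/a=\sum_{t\mid a,\,(t,m)=1}\mu(t)/t$. Its sum over $a\le y$, $a\equiv a_0\pmod m$, is $ym^{-1}\prod_{p\nmid m}(1-p^{-2})+O(\cL)$. So the box contains
\[
\frac{|I_2||I_3|}{\zeta(2)\,|SL_2(\Z/m)|}\int_{I_1}\frac{da}a+O(X^{o(1)}mA^{1/2}B)
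\]
matrices. Cut the support of $\Psi$ into cubes of side about $A^{-1/8}$, and replace $\Psi$ by a constant on each. The total error is $O(mX^{1+o(1)}A^{-1/8})$. Comparison with the case $m=1$ proves the lemma.
\end{proof}

Put $T=X/Y$. For $z\in\mathcal Z=[B/(7A),6B/A]$ let
\[
\cS_z=\{(a,b)\in\Z^2:\ \gcd(a,b)=1,\ A/2\le a\le3A,\ z<b/a\le ze^{1/T}\}.
\]
For vectors $P_i=(a_i,b_i)$ write $\Delta_{ij}=a_ib_j-a_jb_i$. The slopes $b/a$ lie in an interval of length $O(Y/A^2)$ and are $\gg A^{-2}$ apart. Hence $|\cS_z|\ll Y$, and $\Delta_{12}\ll Y$ on $\cS_z^2$. Given $P_1$ and $\Delta_{12}$, there are $O(1)$ choices of $P_2\in\cS_z$, since any two differ by a multiple of $P_1$.

\begin{lemma}\label{lem:8}
For $0<\eps<1$ there is a $Q$ such that, for large $X$, the following holds for all $z\in\mathcal Z$ outside a set of $dz/z$-measure $O(\eps)$. If $\theta\in\fm(Q)$ and $|\phi|,|\phi'|\le1$, then
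\[
\Bigl|\sum_{P_1,P_2\in\cS_z}\phi(P_1)\phi'(P_2)e(\theta\Delta_{12})\Bigr|\le\eps Y^2 .
\]
\end{lemma}

\begin{proof}
Choose a reduced fraction $r/s$ with $s\le A/L$ and $|z-r/s|\le L/(sA)$. The $z$ with $s\le\eps A/L$ have measure $O(\eps)$, and we discard them. Complete $(s,r)$ to a basis of determinant $1$ by $(s',r')$, with $0\le s'<s$. If $(a,b)=x(s,r)+y(s',r')$ lies in $\cS_z$, then $y=sb-ra\ll L$ and $x=(a-ys')/s\ll L/\eps$.

In these coordinates $\Delta_{12}=x_1y_2-y_1x_2$. So the sum is $O(Y\|\mathbf N\|^2)$, where $\mathbf N$ is the matrix $(e(\theta xy))$ with $|x|,|y|\le L'$ and $L'\asymp L/\eps$.

By Dirichlet's theorem $\theta$ is within $Q/(tY)$ of a reduced fraction with denominator $t\le Y/Q$, and $t>Q$ since $\theta\in\fm(Q)$. For $x$ in an interval of length $t/2$ the points $x\theta$ are $1/(2t)$ apart modulo $1$. The large sieve gives
\[
\|\mathbf N\|^2\ll(1+L'/t)(L'+t)\ll\eps^{-2}Y/Q+L/\eps ,
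\]
which suffices for large $Q$.
\end{proof}

For $0<\rho\le10^{-6}$ call an integer \emph{rough} if all its prime factors exceed $X^\rho$. Fix $f_\rho$ of width $\rho$ with $f_\rho(0)=1$, so that $\nu_{f_\rho}=\cL$ on rough integers.

\begin{lemma}\label{lem:9}
Let $\alpha,\beta$ be real, bounded by $\cL$ in absolute value, and supported on the rough integers in $(A,2A]$ and $(B,2B]$. Put $\phi=V\cdot(\alpha*\beta)$. For each $\eps>0$ there is a $Q$, independent of $\cH,A,B,\alpha,\beta$, such that $\cE_\phi\le\eps$ on $\fm(Q)$ for large $X$.
\end{lemma}

\begin{proof}
Constants here may depend on $\rho$. We have $|\alpha|*|\beta|\ll\cL^2$, so $\|\phi\|_2^2\ll\cL^{O(1)}$. Put
\[
S(u)=\sum_{u<n\le ue^{1/T}}\phi(n)e(n\theta).
\]
The sum of $\phi(n)e(n\theta)$ over $(y,y+M]$ equals $T\int_y^{y+M}S(u)\,du/u$, apart from terms within $O(Y)$ of the ends. Cauchy's inequality gives
\begin{equation}\label{eq:S}
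\cE_\phi(\theta)\ll Y^{-2}\int|S(u)|^2\frac{du}u+o(1).
\end{equation}

\emph{Passage to lattice points.} Expand the square, writing the two integers as $a_1b_2$ and $a_2b_1$. The integration gives the weight
\[
\bigl(1/T-|\log(b_1/a_1)-\log(b_2/a_2)|\bigr)_+ .
\]
This is also the $dz/z$-measure of the $z$ for which both slopes lie in $(z,ze^{1/T}]$. If $P_1$ or $P_2$ is not primitive, then a prime above $X^\rho$ divides $\Delta_{12}=O(Y)$, so $a_1b_2=a_2b_1$. Such terms contribute $O(Y\cL^{O(1)})$. Thus, up to $o(Y^2)$, the integral in \eqref{eq:S} is
\[
\int_{\mathcal Z}\sum_{P_1,P_2\in\cS_z}\alpha(a_1)\beta(b_1)\alpha(a_2)\beta(b_2)\,\cK(P_1,P_2)\frac{dz}z,
\]
with the Hermitian kernel
\[
\cK(P_1,P_2)=V(a_1b_2)V(a_2b_1)e(\theta\Delta_{12}).
\]
Let $0\le\chi\le1$ be a Lipschitz function equal to $1$ on $[1,2]$ and supported in $[1/2,3]$. Put $\chi(P)=\chi(a/A)\chi(b/B)$ and $\varpi(P)=\chi(P)\nu_{f_\rho}(a)\nu_{f_\rho}(b)$. By \eqref{eq:tr} and H\"older's inequality the last integral is $O((\Sigma_0\Sigma_1)^{1/4})$, where
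\begin{align*}
\Sigma_0&=\int_{\mathcal Z}\Bigl(\sum_{P\in\cS_z}\varpi(P)\Bigr)^4\frac{dz}z,\\
\Sigma_1&=\int_{\mathcal Z}\sum_{\mathbf P\in\cS_z^4}\ \prod_{i\bmod4}\varpi(P_i)\cK(P_i,P_{i+1})\frac{dz}z .
\end{align*}

\emph{Removal of the weights.} Write $P_i=\gamma u_i$, as column vectors, with $\gamma\in SL_2(\Z)$ and $u_1=(1,0)$. For given $\mathbf P$ the entry $c$ of $\gamma$ runs over a class modulo $a$. So $\mathbf P$ is counted exactly once if we attach the weight $(1-|c/a|)_+$. The vectors $u_i=(x_i,y_i)$ are then primitive and of size $O(Y)$, and they determine all $\Delta_{ij}$.

For fixed $\mathbf u$, the cutoffs and the integration over $z$ give the factor $\Psi(\gamma)/T$, where
\[
\Psi(\gamma)=\Bigl(1-\Bigl|\frac ca\Bigr|\Bigr)_+\Bigl(1-T\max_{i,j}\log\frac{b_i/a_i}{b_j/a_j}\Bigr)_+\prod_i\chi(P_i).
\]
Since $a_i=x_ia+y_ic$ and $b_i/a_i=(b/a)(1+y_i/(a_ib))$, this function satisfies the conditions of Lemma \ref{lem:7}. The sieve weights are attached to the $8K$ forms
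\begin{equation}\label{eq:forms}
a_i,\quad b_i,\quad a_ib_j+h\qquad(j\equiv i\pm1\ (\mathrm{mod}\ 4),\ h\in\cH\setminus\{0\}).
\end{equation}
Their widths add up to at most $16\cdot10^{-6}$. On expansion, both the number of terms and their moduli $m$ are at most $X^{32\cdot10^{-6}}$, and each term involves at most $m^3$ classes $\gamma_0$. By Lemma \ref{lem:7} we may therefore, with total error $o(1)$, replace the product of the sieve weights by its expectation when $\gamma$ is uniform in $SL_2(\mathbb F_p)$, independently for each $p$.

\emph{The local factors.} The first row of $\gamma$ is a uniform non-zero vector, and the $a_i$ are non-zero linear forms in it. The second row is then determined up to adding $t$ times the first, with $t$ uniform in $\mathbb F_p$. This adds $ta_j$ to $b_j$. Hence each form in \eqref{eq:forms} vanishes with probability at most $3/p$, and we have a model.

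Suppose now that
\begin{equation}\label{eq:good}
\Delta_{ij}\notin\cH-\cH\pmod p\qquad(i\ne j).
\end{equation}
The event $S_p\ne\emptyset$ is the union of the $8\omega_p$ events $a_i=0$, $b_j=0$, and $a_ib_j=\ell$, where $j\equiv i\pm1$ and $\ell$ is a non-zero class in $-\cH$. We claim that each of these has probability $1/p+O(p^{-2})$, and that any two hold together with probability $O(p^{-2})$.

The $a_i$ are pairwise non-proportional. So the first four events are disjoint, of probability $1/(p+1)$. Given the first row, each other event has probability at most $1/p$, with equality if no $a_i$ vanishes. (When $a_j=0$ we have $b_j\ne0$ and $a_ib_j=\Delta_{ij}\ne\ell$.) Label these events by $(i,j,\ell)$, using $(j,j,0)$ for $b_j=0$. If no $a_i$ vanishes, then $(i,j,\ell)$ and $(i',j',\ell')$ can hold together only when
\[
\ell'a_ia_j-\ell a_{i'}a_{j'}=\Delta_{jj'}a_ia_{i'} .
\]
This quadratic condition on the first row has probability $O(1/p)$, unless it is an identity. Suppose it is an identity. If $\ell=\ell'=0$, then $j=j'$ and the events coincide. Otherwise we may assume $\ell\ne0$. Then $a_i$ divides $a_{i'}a_{j'}$, so $i\in\{i',j'\}$. There are three cases.
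\begin{itemize}
\item If $\ell'=0$, then $i'=j'=i$ and $\ell=\Delta_{ij}$.
\item If $\ell'\ne0$ and $i\ne i'$, then by symmetry $(i',j')=(j,i)$, and $\ell-\ell'=\Delta_{ij}$.
\item If $\ell'\ne0$ and $i=i'$, then $\ell'a_j-\ell a_{j'}=\Delta_{jj'}a_i=\Delta_{ij'}a_j-\Delta_{ij}a_{j'}$. So either the events coincide or $\ell=\Delta_{ij}$.
\end{itemize}
For distinct events each case contradicts \eqref{eq:good}. This proves the claim.

Call $\mathbf P$ generic if $\Delta_{ij}\notin\cH-\cH$ for all $i\ne j$. Its model is then regular. By Lemma \ref{lem:1} the expectation of the weights, including the factor $\fS^{-8}$, is $c_3s(\mathbf P)+o(1)$. Here $c_3\ll1$ is a constant and $s=\prod_ps_p$, with
\[
s_p(\mathbf P)=\PP(S_p=\emptyset)(1-\omega_p/p)^{-8}.
\]
We have $s_p=1+O(1/p)$ always, and $s_p=1+O(p^{-2})$ under \eqref{eq:good}. So Lemma \ref{lem:2} applies on the generic part of $\cS_z^4$, with the functions $\Delta_{ij}+h-h'$ and with $D\ll Y$, $E\ll Y^3$. There are $O(Y^3)$ non-generic $\mathbf P\in\cS_z^4$, and for them the expectation is $O(\cL^{O(1)})$. Therefore
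\begin{multline*}
\Sigma_1=c_3\int_{\mathcal Z}\sum_{\mathbf P\in\cS_z^4}s_{\le v}(\mathbf P)\prod_{i\bmod4}\chi(P_i)e(\theta\Delta_{i,i+1})\frac{dz}z\\
+O(v^{-1/2}Y^4)+o(Y^4).
\end{multline*}
The same argument without $V$, that is, with $\{0\}$ in place of $\cH$, gives $\Sigma_0\ll Y^4$.

The function $s_{\le v}$ is $O_v(1)$ and depends only on $\mathbf P$ modulo $\prod_{p\le v}p$. Split $\mathbf P$ into these classes, fix $P_3$ and $P_4$, and apply Lemma \ref{lem:8}, with a parameter $\eps_1$, to $P_1$ and $P_2$. We obtain
\[
\Sigma_1\ll\bigl(v^{-1/2}+O_v(\eps_1)+o(1)\bigr)Y^4 .
\]
It remains to choose $v$ large and then $\eps_1$ small. Neither choice depends on $\cH$.
\end{proof}

Fix $f_*$ of width $1/50$ with $f_*=1$ on $[0,1/100]$. Then $\nu_*=\nu_{f_*}V$ is a product weight, and $F=\nu_*1_\cP1_\cI$.

\begin{lemma}\label{lem:10}
For each $\eps>0$ there is a $Q$, independent of $\cH$, such that $\cE_F\le\eps$ on $\fm(Q)$ for large $X$.
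\end{lemma}

\begin{proof}
Write $F=\nu_*1_\cI-\phi_1-\phi_2$, where $\phi_1$ and $\phi_2$ are the restrictions of $\nu_*1_\cI$ to the non-rough integers and to the rough composite integers. We treat the three terms separately.

For $\nu_*1_\cI$ we use the second expression in \eqref{eq:E}. By Lemmas \ref{lem:2} and \ref{lem:3}, the correlation $R(d)$ may be replaced by $c(\nu_*)^2s_{\le v}(0,d)$ at a cost $O(v^{-1/2})+o(1)$. This function has period $\prod_{p\le v}p$. If $Q$ exceeds the period, the resulting Fej\'er sums contribute $O_v(Y^2/M^2)$ on $\fm(Q)$.

For $\phi_1$, H\"older's inequality, \eqref{eq:mom} and Lemma \ref{lem:3}(c) give
\[
\cE_{\phi_1}(\theta)\le\cE_{\phi_1}(0)\ll\Bigl(\frac1X\sum_n\phi_1(n)\Bigr)^{2/3}\ll\rho^{4/3}.
\]
We fix $\rho$ small.

In $\phi_2$ we may ignore the $O(X^{1-\rho})$ rough integers which are not squarefree. Let $\sigma\le\rho/400$ be small and positive. The \emph{type} of a rough squarefree integer is the multiset of the numbers $[\log p/(\sigma\cL)]$, taken over its prime factors. There are at most $2/\rho$ factors, so only boundedly many types occur in $\cI$, and $\lambda_{f_*}^2$ varies by $O_\rho(\sigma)$ within a type. Replace it on each type by its value at one representative $n\in\cI$. This changes $\phi_2$ by $O_\rho(\sigma)\nu_{f_\rho}V1_\cI$, which by \eqref{eq:mom} is acceptable for small $\sigma$. We fix $\sigma$.

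Consider a composite representative $n$ with $\lambda_{f_*}(n)\ne0$. It is a product of two factors $\ge X^{1/100}$. This is clear if its largest prime factor $p$ is at most $X^{1/2}$. If $p>X^{1/2}$ and $n/p<X^{1/100}$, then $\lambda_{f_*}(n)=\sum_{d\mid n/p}\mu(d)=0$, contrary to our assumption.

Let $\alpha_0,\beta_0$ be the indicators of the types of these two factors. They are supported on integers $\ge X^{1/200}$. On squarefree integers, $\alpha_0*\beta_0$ is a positive integer multiple of the indicator of the type of $n$. Dyadic subdivision now writes $\cL V\cdot(\alpha_0*\beta_0)$ on $\cI$ as a sum of $O(\cL)$ functions $\cL^{-1}\phi$, with $\phi$ as in Lemma \ref{lem:9}. Since $\cE_{\phi1_\cI}\le\cE_\phi+o(1)$, that lemma and the triangle inequality finish the proof.
\end{proof}

We can now prove Lemma \ref{lem:6}. Since $0\le F\le\nu_*1_\cI$, \eqref{eq:mom} gives
\begin{equation}\label{eq:R8}
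\sum_{|d|\le2M}R_F(d)^8\ll M,
\end{equation}
and in particular $\|F\|_\Box\ll1$. Take $\eps$ and $Q$ as in Lemma \ref{lem:10}, let $Q!\mid q$, and put $\psi=F-F^\flat$. On $\fm(Q)$ we have $\cE_\psi\le4\eps$. Outside $\fm(Q)$ we have $\|q\theta\|\le qQ/Y$, so for every real $\xi$
\[
\bigl|1-\E_{l\le L}e(ql\xi)\bigr|\cdot\bigl|\E_{j\le M}e(j(\theta-\xi))\bigr|\ll qL\Bigl(\frac1M+\frac QY\Bigr)\ll\frac{qQ}L .
\]
There Parseval's identity gives $\cE_\psi\ll(qQ/L)^2\|F\|_2^2=o(1)$. Thus $\cE_\psi\le4\eps$ everywhere.

Put $\Xi(d)=(1-|d|/M)_+R_\psi(d)$. The function $R_\psi$ is a linear combination of translates of $R_F$ by at most $qL$, with coefficients of total absolute value at most $4$. By \eqref{eq:E} and \eqref{eq:R8},
\begin{equation}\label{eq:Xi}
\sum_d\Xi(d)^8\ll M,\qquad\sup_\theta\Bigl|\sum_d\Xi(d)e(d\theta)\Bigr|\le4\eps M .
\end{equation}
Moreover $\|\psi\|_\Box^4=M^{-1}\sum_d\Xi(d)R_\psi(d)\le4|\mathcal B|$, where
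\[
\mathcal B=\frac1{XM^2}\sum_y\ \sum_{1\le j\le M}\ \sum_{|j'|\le3M}F(y+j)F(y+j')\,\Xi_1(j'-j)
\]
and $\Xi_1$ is a suitable translate of $\Xi$ by at most $qL$. It also satisfies \eqref{eq:Xi}.

Apply \eqref{eq:tr} for each $y$, with the majorant $\nu_*$, and then H\"older's inequality and \eqref{eq:mom}. This gives
\[
\mathcal B^4\ll M^{-4}\sum_{\mathbf j}\Pi(\mathbf j)\,\E_y\prod_{i=1}^4\nu_*(y+j_i),
\]
where $1\le j_1,j_3\le M$, $|j_2|,|j_4|\le3M$, and
\[
\Pi(\mathbf j)=\Xi_1(j_2-j_1)\,\Xi_1(j_2-j_3)\,\Xi_1(j_4-j_3)\,\Xi_1(j_4-j_1).
\]
By \eqref{eq:Xi} we have $\sum_{\mathbf j}\Pi(\mathbf j)^2\ll M^4$. So Cauchy's inequality and Lemmas \ref{lem:2} and \ref{lem:3} let us replace the average over $y$ by $c(\nu_*)^4s_{\le v}(\mathbf j)$, at a cost $O(v^{-1/4})+o(1)$.

Split $\mathbf j$ into classes modulo $\prod_{p\le v}p$, and fix $j_3$ and $j_4$. What remains is a bilinear form with kernel $\Xi_1(j_2-j_1)$, in two vectors of Euclidean norm $O(M^{1/2})$. By the second bound in \eqref{eq:Xi} it is $O(\eps M^2)$. Hence
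\[
\mathcal B^4\ll v^{-1/4}+O_v(\eps)+o(1),
\]
with constants independent of $\cH$ and $q$. Choosing $v$ large and then $\eps$ small gives $\|\psi\|_\Box\le\eta$. This proves Lemma \ref{lem:6}.

\begin{thebibliography}{GKKL}

\bibitem[BFM]{BFM} W. D. Banks, T. Freiberg and J. Maynard, On limit points of the sequence of normalized prime gaps, \emph{Proc. London Math. Soc.} 113 (2016), 515--539.

\bibitem[Ben]{Ben} J. Benatar, Goldbach versus de Polignac numbers, arXiv:1505.03104.

\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

\bibitem[GKKL]{GKKL} A. Granville, D. M. Kane, D. Koukoulopoulos and R. J. Lemke Oliver, Best possible densities of Dickson $m$-tuples, as a consequence of Zhang--Maynard--Tao, arXiv:1410.8198.

\bibitem[GT]{GT} B. Green and T. Tao, The primes contain arbitrarily long arithmetic progressions, \emph{Ann. of Math.} 167 (2008), 481--547.

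\bibitem[Gri]{Gri} L. Grimmelt, Goldbach numbers in short intervals -- a nonnegative model approach, arXiv:1910.05187.

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.

\bibitem[JLL]{JLL} Y. Jiang, Y.-K. Lau and G. L\"u, An asymptotic formula for primes of the form $u^2+v^2+1$, arXiv:2611.12467.

\bibitem[KPP]{KPP} J. Kaczorowski, A. Perelli and J. Pintz, A note on the exceptional set for Goldbach's problem in short intervals, \emph{Monatsh. Math.} 116 (1993), 275--282; corrigendum, 119 (1995), 215--216.

\bibitem[KST]{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem[LM]{LM} H. Li and C. Ma, On admissible tuples and prime gaps, arXiv:2612.31565.

\bibitem[Lic]{Lic} J. D. Lichtman, Improved bounds for the binary Chowla conjecture, arXiv:2611.28392.

\bibitem[LWW]{LWW} G. L\"u, Z. Wang and J. Wu, On the Hardy--Littlewood--Chowla conjecture, arXiv:2610.20242.

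\bibitem[May]{May} J. Maynard, Small gaps between primes, \emph{Ann. of Math.} 181 (2015), 383--413.

\bibitem[Mer]{Mer} J. Merikoski, Limit points of normalized prime gaps, \emph{J. London Math. Soc.} 102 (2020), 99--124.

\bibitem[Pin1]{Pin1} J. Pintz, On the difference of primes, arXiv:1206.0149.

\bibitem[Pin2]{Pin2} J. Pintz, Polignac numbers, conjectures of Erd\H{o}s on gaps between primes, arithmetic progressions in primes, and the bounded gap conjecture, arXiv:1305.6289.

\bibitem[Pol1]{Pol1} D. H. J. Polymath, New equidistribution estimates of Zhang type, \emph{Algebra Number Theory} 8 (2014), 2067--2199.

\bibitem[Pol2]{Pol2} D. H. J. Polymath, Variants of the Selberg sieve, and bounded intervals containing many primes, \emph{Res. Math. Sci.} 1 (2014), Art. 12.

\end{thebibliography}

\end{document}
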